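# Langlands parameters for cuspidal representations of GL$_n$ of arbitrary Swan conductor

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a non-Archimedean local field. We compute, by explicit finite character sums attached to a simple type, the restriction to wild inertia of the Langlands parameter of any cuspidal representation of $\mathrm{GL}_n(F)$. There is no condition on $n$, on the Swan conductor, or on the characteristic or residual characteristic of $F$. Known tame reductions and finitely many local constants then determine the whole parameter. In particular, we decide which parameters are primitive, and find their imprimitivity fields.

---

Bushnell and Henniart [5] found the Langlands parameters of the cuspidal representations of $\mathrm{GL}_n(F)$ of Swan conductor one. They pass to a tame extension over which the parameter is induced, identify its restriction to wild inertia, and remove the remaining ambiguity by means of the determinant and a local constant. This paper carries out the same three steps for an arbitrary cuspidal representation.

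**1.** Let $p$ be the residual characteristic of $F$. Call a cuspidal representation *totally wild* if its parameter is irreducible on the wild inertia group $\mathscr P_F$. The memoir [6] describes the correspondence in terms of the totally wild case, which it leaves open.

That case has been worked out for $n=p$ (Kutzko [21], Mœglin [23]), for Swan conductor one ([5], completed by Imai and Tsushima [18]), and recently for $n=4$ (Ueda [26]). For Swan conductor prime to $p$, the paper [7] gives the ramification structure of the parameter. Scholze [25] characterizes the traces of all parameters, by test functions defined through the cohomology of deformation spaces.

**2.** Our starting point is a reciprocity formula. Let $\pi$ be a totally ramified cuspidal representation of $\mathrm{GL}_n(F)$, with parameter $\sigma$. Let $\Theta_\pi$ be its character on elements with Eisenstein characteristic polynomial. This is a finite sum of character values of the type.

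Let $E/F$ be totally ramified of degree $n$, and obtained by a succession of cyclic extensions. To each step, with defining character $\kappa_i$, we attach an elementary operator $\Omega_{\kappa_i}$, independent of $\pi$ and given by (3.1.1). For every prime element $\varpi$ of $E$, we prove
$$
\sum_{\chi:\ \mathrm{Ind}_{E/F}\chi\,\cong\,\sigma}\chi(\varpi)\;=\;\lambda_{E/F}(\psi)\,q^{-w_{E/F}/2}\,\big(\Omega_{\kappa_t}\cdots\Omega_{\kappa_1}\Theta_\pi\big)(\varpi).
$$
Here $\lambda_{E/F}$ is the Langlands constant, $w_{E/F}$ the wild part of the differental exponent, and $q$ the size of the residue field. The right side thus decides whether $\sigma$ is induced from $E$ and, if it is, displays the inducing characters exactly. Summing over $E$ gives the traces of Frobenius elements (5.2).

**3.** A primitive parameter is not induced at all. We show that one explicit tame extension $T/F$, depending only on $r$, makes every totally wild parameter of dimension $p^r$ accessible to the formula (6.1). Since simple characters lift explicitly to $T$, we obtain $\sigma|_{\mathscr P_F}$ for every cuspidal $\pi$. This is the main theorem (6.2). In 6.3 we recover $\sigma$ itself, and in 6.4 the invariants studied in [5].

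**4.** The deep input is the automorphic induction equation of Henniart and Herb [14], with the uniformity of its constant due to Henniart and Lemaire [15], [16]. That equation takes a twisted character and returns an ordinary one, so it cannot be iterated as it stands. The operator $\Omega_\kappa$ supplies the passage from ordinary characters to twisted ones. It comes from the classical open orbit of the mirabolic group in the dual of its Lie algebra.

For $n=2$, our formula is a version of the Gelfand–Graev character formula [9]. Langlands [22] asked for analogues of the latter, and Johnstone [19] gave one for unramified tori of prime degree and large $p$. In characteristic zero, the constant in the automorphic induction equation was studied by Hiraga and Ichino [17]. We compute it directly, in all characteristics, from the Gauss sums of Bushnell and Fröhlich [1].

**5.** There are two limitations. First, the answer is given by finite sums, which we do not evaluate in closed form. In Swan conductor one, the polynomial of [5] remains the more economical description. Second, unless the reciprocity formula applies over $F$ itself, the last unramified twist is fixed by local constants, as in [5].

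## 1. Preliminaries and notation

**1.1.** Let $\mathfrak o$ be the valuation ring of $F$, $\mathfrak p$ its maximal ideal, and $q=|\mathfrak o/\mathfrak p|$. Let $\mathscr W_F$ be the Weil group of a separable closure $\bar F/F$. We identify characters of $\mathscr W_F$ and $F^\times$ by the Artin map $\mathbf a_F$, which takes geometric Frobenius elements to prime elements.

Write $\pi\mapsto{}^L\pi$ for the Langlands correspondence from the set $\mathscr A_n(F)$ of irreducible cuspidal representations of $\mathrm{GL}_n(F)$ to the set $\mathscr G_n(F)$ of irreducible $n$-dimensional representations of $\mathscr W_F$.

Fix a character $\psi\neq1$ of $F$ and put $\psi_K=\psi\circ\mathrm{Tr}_{K/F}$. Write
$$\varepsilon(\pi,s,\psi)=q^{\mathrm f(\pi,\psi)(\frac12-s)}\,\varepsilon(\pi,\psi),$$
and similarly for pairs. If $\mathrm{Sw}(\pi)\ge1$, then $\mathrm f(\pi,\psi)\equiv\mathrm{Sw}(\pi)\pmod n$. The two are equal if $\psi$ has level one, that is, if it is trivial on $\mathfrak p$ but not on $\mathfrak o$.

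Let $K/F$ be separable and totally ramified, with differental exponent $d(K|F)$. Set $w_{K/F}=d(K|F)-[K:F]+1$. If $\tau$ is a representation of $\mathscr W_K$ of dimension $m$, then ([3] §30)
$$
\begin{aligned}
\mathrm{Sw}(\mathrm{Ind}_{K/F}\tau)&=\mathrm{Sw}(\tau)+m\,w_{K/F},\\
\varepsilon(\mathrm{Ind}_{K/F}\tau,s,\psi)&=\lambda_{K/F}(\psi)^m\,\varepsilon(\tau,s,\psi_K).
\end{aligned}\tag{1.1.1}
$$
In a totally ramified tower $E\supset K\supset F$, it follows that
$$
w_{E/F}=w_{E/K}+[E:K]\,w_{K/F},\qquad \lambda_{E/F}(\psi)=\lambda_{E/K}(\psi_K)\,\lambda_{K/F}(\psi)^{[E:K]}.\tag{1.1.2}
$$

**1.2.** Let $V$ be an $F$-space of dimension $n$, $A=\mathrm{End}_F(V)$ and $G=A^\times$. Fix a strictly decreasing lattice chain $(L_i)_{i\in\mathbb Z}$ with $\mathfrak pL_i=L_{i+n}$, and a vector $v\in L_0\smallsetminus L_1$. Put
$$
\mathfrak K_j=\{g\in G: gL_i=L_{i+j}\text{ for all }i\},\qquad \mathfrak K=\bigcup_j\mathfrak K_j,
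$$
$$
M=\{g\in G:gv=v\},\qquad M_0=M\cap\mathfrak K\subset\mathfrak K_0 .
$$
The symbol $\mathrm{Av}$ denotes the mean for normalized Haar measure.

A representation $\pi\in\mathscr A_n(F)$ is *totally ramified* if no non-trivial unramified twist fixes it. Equivalently, ${}^L\pi$ is irreducible on inertia. By [8] (6.2.5), (8.4.1), such a $\pi$ is compactly induced from an extended maximal simple type $(\mathbf J,\Lambda)$ with $\mathbf J\subset\mathfrak K$.

Let $\rho=\mathrm{Ind}_{\mathbf J}^{\mathfrak K}\Lambda$, acting on a space $W$, so that $\pi=c\text{-}\mathrm{Ind}_{\mathfrak K}^G\rho$. No non-trivial unramified twist fixes $\rho$, so $\rho|_{\mathfrak K_0}$ is irreducible. Extending $\mathrm{tr}\,\Lambda$ by zero, define
$$
\Theta_\pi(\gamma)=\mathrm{tr}\,\rho(\gamma)=\sum_{x\in\mathfrak K/\mathbf J}\mathrm{tr}\,\Lambda(x^{-1}\gamma x),\qquad\gamma\in F^\times\mathfrak K_1.\tag{1.2.1}
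$$
If $\sigma={}^L\pi$, we also write $\Theta_\sigma$. An unramified twist merely multiplies $\Theta_\pi|_{\mathfrak K_1}$ by a constant, so *in §§2–5 all representations are taken to be unitary*.

Suppose $K/F$ is totally ramified, $V$ is a $K$-space of dimension $m$, and $\mathfrak p_KL_i=L_{i+m}$ for all $i$. We then say that $K$ is *adapted* to $V$. A superscript $K$ denotes objects formed over $K$ with the same chain and the same $v$. Thus $\mathfrak K^K_j=\mathfrak K_j\cap G^K$.

**1.3.** Fix a basis $e_1=v,e_2,\dots,e_n$ of $V$ and put $\omega=e_1\wedge\dots\wedge e_n$. Let $N\subset M$ be the upper unitriangular group, and $\psi_N(u)=\psi(\sum u_{i,i+1})$.

Let $\kappa$ be a character of $F^\times$, and let $\pi$ be cuspidal with $\kappa\pi\cong\pi$. There is a unique operator $\Phi$ on the space of $\pi$ which fixes the $(N,\psi_N)$-Whittaker functionals and satisfies
$$
\Phi\,\pi(g)=\kappa(\det g)\,\pi(g)\,\Phi,\qquad g\in G.\tag{1.3.1}
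$$
On regular elements, the distribution $h\mapsto\mathrm{tr}(\pi(h)\Phi)$ is a function $\mathrm{tr}^\kappa\pi$.

Let $K/F$ be cyclic of degree $d$, with group $\{g_1,\dots,g_d\}$, and let $\kappa$ have kernel $\mathrm N_{K/F}K^\times$. Let $V$ be a $K$-space of dimension $m$. For $\gamma\in G^K$, with characteristic polynomial $Q$ over $K$, put
$$\delta(\gamma)=\prod_{i<j}\mathrm{Res}(Q^{g_i},Q^{g_j}).$$
Choose $b\in K^\times$ such that $b\delta(\gamma)\in F$ for all $\gamma$.

**Automorphic Induction Equation.** *There is a constant $c_0\ne0$ with the following property. Let $\pi_1\in\mathscr A_m(K)$ and $\pi\in\mathscr A_n(F)$ satisfy ${}^L\pi=\mathrm{Ind}_{K/F}{}^L\pi_1$. If $\gamma\in G^K$ is elliptic regular in $G$, then*
$$
\mathrm{tr}^\kappa\pi(\gamma)=c_0\,\kappa(b\delta(\gamma))\,|b\delta(\gamma)|^{-1}\,|\det\gamma|^{(n-m)/2}\sum_i\mathrm{tr}\,\pi_1^{g_i}(\gamma).
$$

The equation is from [14], [16], and its compatibility with the Langlands correspondence is in [13], [16]. That $c_0$ is independent of $\pi_1$ is the Uniform Induction Theorem of [15], [16], used in [4] and [6]. The square of $\kappa(b\delta(\gamma))$ is constant, so the choice between $\kappa$ and $\kappa^{-1}$ in this factor is immaterial.

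## 2. Eisenstein elements

**2.1.** We describe the conjugacy classes in $\mathfrak K_1$.

**Lemma.** *Let $\gamma\in\mathfrak K_1$.*

1. *The vectors $v,\gamma v,\dots,\gamma^{n-1}v$ form an $\mathfrak o$-basis of $L_0$, and the characteristic polynomial $P_\gamma$ is Eisenstein.*
2. *We have $\mathfrak K=M_0F[\gamma]^\times$. If $x\in G$ and $x^{-1}\gamma x\in\mathfrak K$, then $x\in\mathfrak K$.*
3. *The fibres of $\gamma\mapsto P_\gamma$ are the $M_0$-conjugacy classes in $\mathfrak K_1$. This map takes Haar measure to a multiple of additive Haar measure on the set of Eisenstein polynomials.*

*Proof.* Part (1) holds because $\gamma^iv\in L_i\smallsetminus L_{i+1}$. So $\mathfrak o[\gamma]$ is the valuation ring of the field $F[\gamma]$, the $L_i$ are all of the $\mathfrak o[\gamma]$-lattices, and $V=F[\gamma]v$. This gives (2). If $P_\gamma=P_{\gamma'}$, the map $\gamma^iv\mapsto\gamma'^iv$ lies in $M_0$ and conjugates $\gamma$ to $\gamma'$.

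For $l\in\mathrm{Hom}_{\mathfrak o}(L_0,\mathfrak p)$, the element $\gamma+v\otimes l$ maps each $L_i$ into $L_{i+1}$. It lies in $\mathfrak K_1$ exactly when its determinant is prime. Its characteristic polynomial is
$$P_\gamma(t)-l\big(\mathrm{adj}(t-\gamma)\,v\big).$$
The coefficients of $\mathrm{adj}(t-\gamma)v$ form a basis of $L_0$. We therefore get an affine bijection from the set of $l$ to $t^n+\sum_{i<n}\mathfrak pt^i$. The last assertion follows by Fubini's theorem. ∎

**2.2.** Let $\pi$ be totally ramified, and define $(\rho,W)$ as in 1.2.

**Lemma.**

1. *The function $\Theta_\pi$ is the character of $\pi$ on $F^\times\mathfrak K_1$.*
2. *If $B$ is a unitary operator on $W$, then $\mathrm{Av}_{\mathfrak K_1}|\mathrm{tr}(\rho(\gamma)B)|^2=1$. If $\pi'$ is totally ramified and not an unramified twist of $\pi$, then $\Theta_\pi$ and $\Theta_{\pi'}$ are orthogonal on $\mathfrak K_1$.*
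3. *We have $\kappa\pi\cong\pi$ if and only if $\kappa(\det\gamma)=1$ for all $\gamma\in\mathfrak K_1$ with $\Theta_\pi(\gamma)\neq0$.*
4. *If $\kappa\pi\cong\pi$, then $\Phi W=W$, and $\mathrm{tr}^\kappa\pi(\gamma)=\mathrm{tr}(\rho(\gamma)\Phi|_W)$ on $F^\times\mathfrak K_1$.*

*Proof.* The space of $\pi$ is $\bigoplus_{x\in G/\mathfrak K}\pi(x)W$, and $\mathfrak K$ permutes the summands with finite orbits. By 2.1, an element of $F^\times\mathfrak K_1$ fixes only the summand $W$. This proves (1).

Part (2) is Schur orthogonality on $\mathfrak K_0$. It shows that $\Theta_\pi|_{\mathfrak K_1}$ determines $\rho$. This gives (3), and shows that $\kappa\pi\cong\pi$ implies $\kappa\rho\cong\rho$. By Frobenius reciprocity, $\rho$ occurs once in $\pi$, so $\Phi W=W$. Hence $\Phi$ preserves every summand, and (4) follows as (1) did. ∎

**2.3.** Give $A$ the self-dual measure for $\psi\circ\mathrm{tr}$.

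**Lemma.** *Let $\pi\in\mathscr A_n(F)$ have Swan conductor $a\ge1$, with $a\equiv-1\pmod n$. Put $\mathrm f=\mathrm f(\pi,\psi)$. Then $\pi$ is totally ramified, $\mathfrak K_{-\mathrm f}\subset F^\times\mathfrak K_1$, and for $y\in A$,*
$$
\int_{\mathfrak K_{-\mathrm f}}\rho(X^{-1})\,\psi(\mathrm{tr}\,Xy)\,|\det X|^{-n/2}\,dX=
\begin{cases}\varepsilon(\pi,\psi)\,\rho(y),&y\in\mathfrak K_0,\\0,&y\notin\mathfrak K_0.\end{cases}\tag{2.3.1}
$$
*Moreover,*
$$
\mathrm{Av}_{X\in\mathfrak K_{-\mathrm f}}\ \overline{\Theta_\pi(X)}\,\psi(\mathrm{tr}\,X)=\frac{q^{(1-a)/2}}{q-1}\,\varepsilon(\pi,\psi).\tag{2.3.2}
$$

*Proof.* We have $\mathrm f\equiv-1\pmod n$. An unramified self-twist of $\pi$ has order dividing both $n$ and $\mathrm f$, so it is trivial.

The coefficients of $\rho$, extended by zero, are coefficients of $\pi$. Since $L(\pi,s)=1$, the two sides of the Godement–Jacquet functional equation [11] are Laurent polynomials in $q^{-s}$. Comparing the term from $\mathfrak K_0$ with the term from $\mathfrak K_{-\mathrm f}$ gives, for all $h\in C_c^\infty(A)$,
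$$
\int_{\mathfrak K_{-\mathrm f}}\Big(\int_A h(y)\psi(\mathrm{tr}\,Xy)\,dy\Big)\rho(X^{-1})\,|\det X|^{-n/2}dX=\varepsilon(\pi,\psi)\int_{\mathfrak K_0}h(y)\rho(y)\,dy .
$$
This is (2.3.1); compare [1].

Take traces at $y=1$. The mean in (2.3.2) is then $\varepsilon(\pi,\psi)$ times
$$\dim W\cdot q^{\mathrm fn/2}\big/\mathrm{vol}(\mathfrak K_{-\mathrm f}).$$
This factor is independent of $\psi$, so take $\psi$ of level one. Then $\mathrm f=a$ and $\mathrm{vol}(\mathfrak K_{-a})=q^{an-n/2}(q-1)^n$.

As $a$ is prime to $n$, the type comes from a minimal element $\beta$. In the notation of [8] 3.1,
$$\mathbf J=F[\beta]^\times U_{\mathfrak a}^{[(a+1)/2]},\qquad H^1=U^1_{F[\beta]}U_{\mathfrak a}^{[a/2]+1}.$$
Therefore
$$\dim W=(\mathfrak K:\mathbf J)\,(J^1:H^1)^{1/2}=(q-1)^{n-1}q^{(n-1)(a-1)/2},$$
and (2.3.2) follows. ∎

## 3. A Fourier multiplier

**3.1.** Let $\mathfrak m=\{x\in A:xv=0\}$, so that $M$ is open in $1+\mathfrak m$. The trace pairing identifies the dual $\mathfrak m^*$ with $A/\mathrm{Hom}(V,Fv)$. Give $\mathfrak m$ and $\mathfrak m^*$ dual Haar measures, and write
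$$\hat f(X)=\int_{\mathfrak m}f(x)\,\psi(-\mathrm{tr}\,Xx)\,dx.$$
For $X\in A$, put
$$\Delta(X)=v\wedge Xv\wedge\dots\wedge X^{n-1}v.$$
This depends only on the image of $X$ in $\mathfrak m^*$. It satisfies $\Delta(gXg^{-1})=\det g\cdot\Delta(X)$ for $g\in M$.

Let $\kappa$ be a character of $F^\times$ of finite order. Let $f$ be a locally constant function on $\mathfrak K_1$, extended by zero to $A$. For $\gamma\in\mathfrak K_1$, define
$$
(\Omega_\kappa f)(\gamma)=\int_{\mathfrak m^*}\kappa\!\left(\frac{\Delta(X)}{\Delta(\gamma)}\right)\int_{\mathfrak m}f(\gamma+\gamma x)\,\psi(-\mathrm{tr}\,Xx)\,dx\,dX.\tag{3.1.1}
$$
The set $\Delta=0$ has measure zero, and the outer integrand is bounded with compact support.

*Example.* If $n=2$ and $f$ is a function $f(t,z)$ of the trace and determinant, then
$$\Omega_\kappa f(t,z)=\int_F\kappa(\xi)\int_Ff(t+x,z)\,\psi(-x\xi)\,dx\,d\xi .$$

Let $\pi$ be totally ramified, and extend $\rho$ by zero. Define an operator on $W$ by
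$$B_\kappa=\int_{\mathfrak m^*}\kappa(\Delta(X)/\omega)\int_{\mathfrak m}\rho(1+x)\,\psi(-\mathrm{tr}\,Xx)\,dx\,dX.$$
The definition, and a change of variables, give respectively
$$
\Omega_\kappa\Theta_\pi(\gamma)=\kappa(\Delta(\gamma)/\omega)^{-1}\,\mathrm{tr}(\rho(\gamma)B_\kappa),\tag{3.1.2}
$$
$$
\rho(g)^{-1}B_\kappa\,\rho(g)=\kappa(\det g)\,B_\kappa,\qquad g\in M_0.\tag{3.1.3}
$$

**3.2.** The point of the definition is the following.

**Proposition.** *If $\kappa\pi\cong\pi$, then $B_\kappa=\Phi|_W$.*

*Proof.* Define $X_0\in A$ by $X_0e_i=e_{i+1}$ for $i<n$, and $X_0e_n=0$. A class in $\mathfrak m^*$ with $\Delta\ne0$ has a unique nilpotent representative, by the determinant formula used in 2.1. It follows that $g\mapsto g^{-1}X_0g$ identifies $M$ with the open set $\Delta\ne0$ of $\mathfrak m^*$. Under this identification, $dX$ becomes a Haar measure times a power of $|\det g|$.

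Put $\mathfrak n=N-1$, and let $\mathfrak n^\perp\subset\mathfrak m^*$ be its annihilator, the image of the upper triangular matrices. The group $N$ acts simply transitively on $X_0+\mathfrak n^\perp$, by volume-preserving affine maps. So the set $\Delta\ne0$ is the disjoint union of the affine spaces
$$Z_g=g^{-1}(X_0+\mathfrak n^\perp)g,\qquad g\in N\backslash M,$$
and $dX$ disintegrates into Haar measures on them. On $Z_g$, we have $\Delta(X)/\omega=\det g^{-1}$.

Take $u\in W$ and $\check u\in W^*$, and set $f_u(x)=\langle\check u,\rho(1+x)u\rangle$. This is the restriction to $M$ of a coefficient of $\pi$. Fourier inversion gives
$$
\int_{Z_g}\hat f_u=C_g\int_N\langle\check\pi(g)\check u,\ \pi(y)\pi(g)u\rangle\,\psi_N(y)^{-1}dy=\ell_g(\pi(g)u).\tag{3.2.1}
$$
Here $C_g>0$ is a constant, and the integral converges because $\pi$ is cuspidal. It defines a Whittaker functional $\ell_g$, independent of $u$. By (1.3.1) and the normalization of $\Phi$,
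$$\ell_g(\pi(g)\Phi u)=\kappa(\det g)^{-1}\,\ell_g(\pi(g)u).$$
Hence $\kappa(\Delta/\omega)\hat f_u$ and $\hat f_{\Phi u}$ have the same integral over each $Z_g$. Integrating over $g$,
$$\langle\check u,B_\kappa u\rangle=\int_{\mathfrak m^*}\hat f_{\Phi u}=f_{\Phi u}(0)=\langle\check u,\Phi u\rangle.\qquad∎$$

*Remark.* The identity (3.2.1) does not require $\kappa\pi\cong\pi$. The Whittaker functions of a cuspidal representation have compact support on $N\backslash M$ [10]. So only finitely many of the sets $|\Delta(X)/\omega|=q^j$ contribute to $\Omega_\kappa\Theta_\pi$. On each, the integrand is locally constant with compact support. Thus $\Omega_\kappa\Theta_\pi(\gamma)$ is a *finite sum*.

**Corollary.** *If $\pi$ is as in 2.3 and $\kappa\pi\cong\pi$, then*
$$
\int_{\mathfrak K_{-\mathrm f}}\rho(X^{-1})\,\kappa(\Delta(X)/\omega)\,\psi(\mathrm{tr}\,X)\,|\det X|^{-n/2}\,dX=\varepsilon(\pi,\psi)\,\Phi|_W .
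$$

*Proof.* Put $y=1+x$, $x\in\mathfrak m$, in (2.3.1). This shows that the Fourier transform of $x\mapsto\varepsilon(\pi,\psi)\rho(1+x)$ is the push-forward to $\mathfrak m^*$ of the measure $\rho(X^{-1})\psi(\mathrm{tr}X)|\det X|^{-n/2}dX$ on $\mathfrak K_{-\mathrm f}$. The integral therefore equals $\varepsilon(\pi,\psi)B_\kappa$. ∎

## 4. Cyclic extensions

In this section, $K/F$ is cyclic, totally ramified of degree $d>1$, and adapted to $V$. We use the notation of 1.3, and abbreviate $w=w_{K/F}$, $\lambda=\lambda_{K/F}(\psi)$.

**4.1.** If $\mathrm{Ind}_{K/F}\tau$ is irreducible on inertia, then so is $\tau$. The right side of the next formula is therefore defined.

**Theorem.** *Let $\sigma\in\mathscr G_n(F)$ be totally ramified. For $\gamma\in\mathfrak K_1^K$,*
$$
\lambda^m\,q^{-mw/2}\,(\Omega_\kappa\Theta_\sigma)(\gamma)=\sum_\tau\Theta_\tau(\gamma),
$$
*where $\tau$ ranges over the elements of $\mathscr G_m(K)$ which induce $\sigma$.*

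The proof occupies the rest of the section. Write $\sigma={}^L\pi$. By Clifford theory, the sum is empty if $\kappa\pi\not\cong\pi$. Otherwise, it runs over $d$ distinct Galois conjugates.

**4.2.** Suppose that $\kappa\pi\not\cong\pi$. The operator
$$B'=\mathrm{Av}_{x\in\mathfrak K/F^\times}\ \kappa(\det x)^{-1}\rho(x)^{-1}B_\kappa\,\rho(x)$$
intertwines $\rho$ with $\kappa\rho$, so it is zero.

For $\gamma\in\mathfrak K_1^K$, we have $F[\gamma]=K[\gamma]$ by comparison of degrees. So $\kappa\circ\det$ is trivial on $F[\gamma]^\times$. Write $x\in\mathfrak K$ as $gy$, with $g\in M_0$ and $y\in F[\gamma]^\times$. By (3.1.3),
$$\kappa(\det x)^{-1}\,\mathrm{tr}\big(\rho(\gamma)\rho(x)^{-1}B_\kappa\rho(x)\big)=\mathrm{tr}(\rho(\gamma)B_\kappa).$$
Averaging gives $\mathrm{tr}(\rho(\gamma)B_\kappa)=\mathrm{tr}(\rho(\gamma)B')=0$. By (3.1.2), the theorem holds in this case.

**4.3.** We compare $\Delta$ with the transfer factor of 1.3.

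**Lemma.**

1. *The functions $\kappa(\Delta(\gamma)/\omega)\,\kappa(b\delta(\gamma))^{-1}$ and $|b\delta(\gamma)|^{-1}|\det\gamma|^{(n-m)/2}$ are constant on $F^\times\mathfrak K_1^K$.*
2. *There is a constant $J>0$ with the following property. Let $f$ be a continuous function of $P_\gamma$ on $\mathfrak K_1$, which vanishes at $\gamma$ unless $\kappa\circ\det$ is trivial on $F[\gamma]^\times$. Then $\mathrm{Av}_{\mathfrak K_1}f=J\,\mathrm{Av}_{\mathfrak K_1^K}f$.*

*Proof.* Decompose $K\otimes_FV=\bigoplus_iV_i$ according to the $g_i$. On $V_i$, the element $\gamma$ has characteristic polynomial $Q^{g_i}$. In monomial bases, the natural map
$$K[t]/(P_\gamma)\longrightarrow\bigoplus_iK[t]/(Q^{g_i})$$
has determinant $\pm\delta(\gamma)$, with a fixed sign, by Vandermonde's formula. Let $\omega^K$ be a basis of $\bigwedge_K^mV$. It follows that
$$\Delta(\gamma)/\omega=b'\,\delta(\gamma)\,\mathrm N_{K/F}\big(\Delta^K(\gamma)/\omega^K\big),$$
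for a constant $b'$, necessarily in $bF^\times$. This gives the first assertion of (1).

By 2.1, both $\Delta/\omega$ and $\Delta^K/\omega^K$ have constant non-zero absolute value on $\mathfrak K^K_1$. The same then holds for $\delta$. The second function in (1) is invariant under $F^\times$, so (1) is proved.

For (2), we may ignore the null set of inseparable polynomials. By class field theory, $\kappa\circ\det$ is trivial on $F[\gamma]^\times$ exactly when $K$ embeds in $F[\gamma]$. This means that $P_\gamma=\prod_iQ^{g_i}$ for an Eisenstein polynomial $Q$ over $K$. The map $Q\mapsto\prod_iQ^{g_i}$ is $d$-to-one onto its image. After extension of scalars, its differential is the Sylvester map
$$(h_i)\longmapsto\sum_ih_i\prod_{j\ne i}Q^{g_j},$$
of determinant $\pm\delta$. Its Jacobian thus has constant non-zero absolute value, and (2) follows from 2.1 Lemma (3). ∎

Now suppose that $\kappa\pi\cong\pi$. Define
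$$\Theta^\kappa(\gamma)=\kappa(\Delta(\gamma)/\omega)^{-1}\,\mathrm{tr}(\rho(\gamma)\Phi|_W),\qquad\gamma\in F^\times\mathfrak K_1 .$$
By 3.2 Proposition, $\Theta^\kappa=\Omega_\kappa\Theta_\pi$ on $\mathfrak K_1$. Combining 1.3, 2.2 and the lemma, we find a constant $c$, *independent of $\pi$*, such that
$$
\Theta^\kappa(\gamma)=c\sum_\tau\Theta_\tau(\gamma),\qquad\gamma\in F^\times\mathfrak K_1^K.\tag{4.3.1}
$$
This holds first for regular $\gamma$, and then for all $\gamma$ by continuity. It remains to show that $c=\lambda^{-m}q^{mw/2}$, and one example suffices.

**4.4.** Choose a large integer $a_1$ such that $a=a_1+mw\equiv-1\pmod n$. Then $a_1\equiv-1\pmod m$, so a minimal stratum provides $\tau\in\mathscr G_m(K)$ of Swan conductor $a_1$. The representation $\sigma=\mathrm{Ind}_{K/F}\tau$ has Swan conductor $a$.

We check that $\sigma$ is irreducible. If it is not, $\tau$ is fixed by a subgroup $\mathrm{Gal}(K/K')$ of prime order $\ell$. So $\mathrm{Ind}_{K/K'}\tau$ is the sum of the twists of one irreducible representation by the $\ell$ characters of that group. As $a_1$ is large, these twists have the same Swan conductor. By (1.1.1), $\ell$ divides $a$. This is impossible, since $\ell$ divides $n$.

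Write $\sigma={}^L\pi$. Then 2.3 Lemma applies to $\sigma$ and to each conjugate of $\tau$, with the same integer $\mathrm f$.

The function $\Theta^\kappa$ is invariant under conjugation by $M_0$. By (1.3.1), it vanishes at $\gamma$ unless $\kappa\circ\det$ is trivial on $F[\gamma]^\times$. No two conjugates of $\tau$ are unramified twists of each other, because $\sigma$ is totally ramified. Apply 4.3 Lemma (2) to $|\Theta^\kappa|^2$. Using 2.2 Lemma (2) and (4.3.1), we get
$$
1=J\,d\,|c|^2.\tag{4.4.1}
$$

Next, multiply the identity of 3.2 Corollary by $\Phi^{-1}$ and take traces. Comparing with the trace of (2.3.1) at $y=1$, we see that $\overline{\Theta^\kappa(X)}\psi(\mathrm{tr}X)$ and $\overline{\Theta_\pi(X)}\psi(\mathrm{tr}X)$ have the same mean over $\mathfrak K_{-\mathrm f}$.

This set is a scalar multiple of $\mathfrak K_1$, so 4.3 Lemma (2) applies to the first mean. The conjugates of $\tau$ have the same local constant relative to $\psi_K$. Using (2.3.2) over both $F$ and $K$, we obtain
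$$
q^{(1-a)/2}\,\varepsilon(\sigma,\psi)=J\,d\,\bar c\ q^{(1-a_1)/2}\,\varepsilon(\tau,\psi_K).
$$
By (4.4.1), $Jd\bar c=c^{-1}$. By (1.1.1), therefore, $c=\lambda^{-m}q^{mw/2}$. This completes the proof of 4.1 Theorem. ∎

## 5. The reciprocity formula

Let $\pi\in\mathscr A_n(F)$ be totally ramified, and put $\sigma={}^L\pi$.

**5.1.** Let $\mathscr E_n(F)$ be the set of totally ramified extensions $E/F$ of degree $n$, inside $\bar F$, which admit a tower
$$F=K_0\subset K_1\subset\dots\subset K_t=E$$
with cyclic steps. Given such a tower, take $V=E$, $L_i=\mathfrak p_E^i$ and $v=1$. Every $K_i$ is adapted to $V$, and $\mathfrak K_1^E$ is the set of prime elements of $E$.

Choose a character $\kappa_i$ of $K_{i-1}^\times$ whose kernel is the norm group of $K_i$. Form $\Omega_{\kappa_i}$ over $K_{i-1}$, using $\psi_{K_{i-1}}$, and follow it by restriction to $\mathfrak K_1^{K_i}$. Define
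$$
S_E(\pi,\varpi)=\lambda_{E/F}(\psi)\,q^{-w_{E/F}/2}\,\big(\Omega_{\kappa_t}\cdots\Omega_{\kappa_1}\Theta_\pi\big)(\varpi).
$$

**Theorem.** *For every prime element $\varpi$ of $E$,*
$$S_E(\pi,\varpi)=\sum_\chi\chi(\varpi),$$
*where $\chi$ ranges over the characters of $E^\times$ such that $\mathrm{Ind}_{E/F}\chi\cong\sigma$. These characters have distinct restrictions to $\mathfrak o_E^\times$.*

*Proof.* Apply 4.1 Theorem $t$ times. The characters $\chi$ correspond bijectively to the chains $\sigma=\tau_0,\tau_1,\dots,\tau_t$, in which $\tau_i$ is a representation of $\mathscr W_{K_i}$ inducing $\tau_{i-1}$. The constants combine by (1.1.2).

If two of the $\chi$ agree on units, they differ by $\eta\circ\mathrm N_{E/F}$, with $\eta$ unramified. Then $\eta\otimes\sigma\cong\sigma$, whence $\eta=1$. ∎

In particular, $S_E$ is independent of the tower, the $\kappa_i$ and $\psi$. By 3.2 Remark and 4.1 Theorem, each stage is a finite sum.

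The inducing characters are read off by Fourier analysis. Their restrictions to $\mathfrak o_E^\times$ are the characters occurring in the function $u\mapsto S_E(\pi,\varpi u)$, and the coefficient of $\chi|_{\mathfrak o_E^\times}$ is $\chi(\varpi)$. We say that these $\chi$ *occur in* $S_E(\pi,\cdot)$.

**5.2.** By (1.1.1), $S_E$ vanishes unless $w_{E/F}\le\mathrm{Sw}(\pi)$. This leaves finitely many fields $E$. Put
$$\nu(\pi)=\frac1n\sum_{E\in\mathscr E_n(F)}\mathrm{Av}_\varpi\,|S_E(\pi,\varpi)|^2 .$$
Let $\bar\sigma$ denote the projective representation defined by $\sigma$.

**Theorem.** *The number $\nu(\pi)$ is an integer. It is positive if the image of $\bar\sigma$ is nilpotent. For every geometric Frobenius element $\phi\in\mathscr W_F$,*
$$
\nu(\pi)\ \mathrm{tr}\,\sigma(\phi)=\sum_{E\in\mathscr E_n(F),\ \phi\in\mathscr W_E}S_E\big(\pi,\mathbf a_E(\phi)\big).\tag{5.2.1}
$$

*Proof.* Consider the pairs $(E,\chi)$ with $E\in\mathscr E_n(F)$ and $\mathrm{Ind}_{E/F}\chi\cong\sigma$. By 5.1, there are $n\nu(\pi)$ of them. The group $\mathscr W_F$ permutes them by conjugation. As $\sigma$ is irreducible, the stabilizer of $(E,\chi)$ is $\mathscr W_E$. So there are $\nu(\pi)$ orbits. By the formula for an induced character, each orbit contributes $\mathrm{tr}\,\sigma(\phi)$ to the right side of (5.2.1).

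Suppose that the image of $\bar\sigma$ is nilpotent and $n>1$. Choose a central element of prime order in that image. Taking commutators with a lift of it gives a character $\kappa$, of prime order, such that $\kappa\otimes\sigma\cong\sigma$. So $\sigma=\mathrm{Ind}_{K/F}\tau$, with $K/F$ cyclic of prime degree. This extension is ramified, since $\sigma$ is totally ramified. The image of $\bar\tau$ is a subquotient of that of $\bar\sigma$. Induction on $n$ now produces a pair $(E,\chi)$. ∎

When $\nu(\pi)>0$, the formula gives the whole character of $\sigma$. Indeed, Schur orthogonality on inertia gives
$$
\mathrm{tr}\,\sigma(x)=n\,\mathrm{Av}_\phi\ \mathrm{tr}\,\sigma(x\phi)\,\overline{\mathrm{tr}\,\sigma(\phi)},\qquad x\in\mathscr W_F,\tag{5.2.2}
$$
the mean being over the geometric Frobenius elements. This determines the character on inertia, and then on the other cosets by iteration and complex conjugation.

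## 6. The Langlands parameter

We now remove all hypotheses on $\pi$.

**6.1.** For $r\ge0$, let $e_r$ be the least common multiple of the integers $p^k-1$, $1\le k\le2r$, with $e_0=1$. Choose a prime element $\varpi_F$ of $F$. Let $T_r(F)$ be the unramified extension, of degree $p^re_r$, of the splitting field of
$$X^{e_r}-\varpi_F .$$
It is a tame Galois extension of $F$.

**Proposition.** *Let $\sigma\in\mathscr G_{p^r}(F)$ be totally wild, and put $T=T_r(F)$. Then $\bar\sigma(\mathscr W_T)$ is a $p$-group.*

We need a fact about linear groups.

**Lemma.** *Let $U$ be a complex space of dimension $p^r$, and $H\subset\mathrm{GL}(U)$ a finite irreducible $p$-group. If $x\in\mathrm{GL}(U)$ normalizes $H$ and has finite order prime to $p$, then $y=x^{e_r}$ is scalar.*

*Proof.* We use induction on $r$, the case $r=0$ being trivial. Let $Z$ be the centre of $H$, and $C/Z$ the $p$-torsion subgroup of the centre of $H/Z$. Each element of $C$ spans an $H$-stable line in $\mathrm{End}(U)$, and distinct cosets of $Z$ give distinct characters of $H$. So $(C:Z)\le p^{2r}$.

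Every element of $\mathrm{GL}_{2r}(\mathbb F_p)$ of order prime to $p$ is killed by $e_r$. Thus $y$ acts trivially on $C/Z$ as well as on $Z$. Having order prime to $p$, it centralizes $C$.

The commutator group $R=[H,y]$ is normal in $H$, is stable under $x$, and centralizes $C$. If $R\subset Z$, the same coprimality argument shows that $y$ centralizes $H$, so $y$ is scalar.

Otherwise, $C_1=RZ\cap C$ is an $x$-stable, abelian, normal subgroup strictly containing $Z$. The characters of $C_1$ extending the central character form an affine space over $\mathbb F_p$. The group $H$ permutes them transitively, so all occur in $U$. As $x$ has order prime to $p$, it fixes one of them. Let $U_1\ne U$ be the corresponding eigenspace.

The centralizer $H_1$ of $C_1$ in $H$ acts irreducibly on $U_1$. By induction, $y$ acts on $U_1$ as a scalar $\zeta$. For $h\in H$, we have $y^{-1}h^{-1}yh\in R\subset H_1$. The operator $\zeta^{-1}h^{-1}yh$ on $U_1$ therefore has $p$-power order. Its order is also prime to $p$, so it is trivial. Hence $y$ acts as $\zeta$ on every $hU_1$, and so on $U$. ∎

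*Proof of the proposition.* Write $\bar\sigma(\mathscr W_F)/\bar\sigma(\mathscr P_F)=\mathrm{Gal}(T_0/F)$, with $T_0/F$ tame. Apply the lemma to the inverse image of $\bar\sigma(\mathscr P_F)$ in $\mathrm{SL}_{p^r}(\mathbb C)$. It shows that $e_r$ kills every element of $\mathrm{Gal}(T_0/F)$ of order prime to $p$. In particular, $e(T_0|F)$ divides $e_r$.

If $T'$ is the splitting field above, the extension $T_0T'/T'$ is therefore unramified. The prime-to-$p$ part of its degree divides $e_r$. So $T_0T/T$ has $p$-power degree. ∎

**6.2.** Let $\pi\in\mathscr A_n(F)$ be arbitrary, and put $\sigma={}^L\pi$. Let $\pi$ contain a simple character attached to an element $\beta$; in level zero, take $F[\beta]=F$. Let $K/F$ be the maximal tame sub-extension of $F[\beta]/F$, embedded in $\bar F$. Put $p^r=[F[\beta]:K]$ and $T=T_r(K)$.

Restricting the simple character to the centralizer of $K$ gives a totally wild endo-class over $K$, of degree $p^r$. Its $T/K$-lift is represented by a simple character $\theta_T$ in $\mathrm{GL}_{p^r}(T)$, constructed explicitly in [2]. Choose any unitary extended maximal simple type containing $\theta_T$, and let $\pi'\in\mathscr A_{p^r}(T)$ be the representation it induces. The function $\Theta_{\pi'}$ is then given by (1.2.1).

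**Theorem.**

1. *There exists $E\in\mathscr E_{p^r}(T)$, with $w_{E/T}\le\mathrm{Sw}(\pi')$, such that $S_E(\pi',\cdot)\ne0$.*
2. *Let $\chi$ occur in $S_E(\pi',\cdot)$, for any such $E$. The representation*
$$\alpha=\mathrm{Ind}_{\mathscr P_E}^{\mathscr P_F}\big(\chi|_{\mathscr P_E}\big)$$
*is irreducible. The restriction $\sigma|_{\mathscr P_F}$ is the sum of the distinct $\mathscr W_F$-conjugates of $\alpha$, each with multiplicity $n/[F[\beta]:F]$.*
3. *The character of $\alpha$ is given by (5.2.1) and (5.2.2), applied to $\pi'$.*

*Proof.* We use the following results of [6] 6.1–6.3. The correspondence induces a bijection between endo-classes over $F$ and $\mathscr W_F$-orbits of irreducible representations of $\mathscr P_F$. The degree of an endo-class is the sum of the dimensions of the members of its orbit. Under a tame base field extension, the lifts of an endo-class correspond to the smaller orbits into which its orbit breaks.

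It follows that $\sigma'={}^L\pi'$ restricts on $\mathscr P_F$ to an irreducible component $\alpha'$ of $\sigma|_{\mathscr P_F}$, of the stated multiplicity. Also, $\alpha'$ extends to a totally wild representation $\sigma_0$ of $\mathscr W_K$. The representations $\sigma'$ and $\sigma_0|_{\mathscr W_T}$ both extend $\alpha'$, so they differ by a tame character. By 6.1 Proposition, the image of $\bar\sigma'$ is a $p$-group.

Now 5.2 gives $\nu(\pi')>0$, which proves (1). By 5.1, $\sigma'=\mathrm{Ind}_{E/T}\chi$. The extension $E/T$ is totally wildly ramified, so Mackey's formula gives $\alpha'=\alpha$. This proves (2) and (3). ∎

**6.3.** We recover $\sigma$ from $\alpha$, following [5] 6.2 and the indications in the introduction of [6].

First, $\alpha$ and $\pi$ determine $\sigma$ up to unramified twist. If $\pi$ is totally wild, this is elementary. The extensions of $\alpha$ to $\mathscr W_F$ are the tame twists of $\sigma$, and a tame character of $p$-power order is unramified. So it suffices to require that $\det\sigma$ be the central character $\omega_\pi$.

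In general, we use the Types Theorem of [6] 7.6. Given $\alpha$ and its endo-class, this specifies the maximal simple type corresponding to each irreducible representation of $\mathscr W_F$ containing $\alpha$. Two cuspidal representations with the same maximal simple type differ by an unramified twist [8] 6.2.

The remaining twist is fixed by induction on $n$. Suppose $n\ge2$. Let $k$ be the greatest common divisor of $n$ and of all the integers $\mathrm f(\pi\times\pi_1,\psi)$, with $\pi_1$ cuspidal of degree less than $n$. Choose finitely many such representations $\pi_i$ which, together with $n$, already give the divisor $k$.

**Proposition.** *Among its unramified twists, $\sigma$ is characterized by the conditions*
$$\det\sigma=\omega_\pi,\qquad\varepsilon(\sigma\otimes{}^L\pi_i,\psi)=\varepsilon(\pi\times\pi_i,\psi)\quad\text{for all }i.$$
*If $\pi$ is totally wild, one $\pi_i$ suffices.*

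*Proof.* The representation $\sigma$ satisfies the conditions. If $\eta\otimes\sigma$ also does, with $\eta$ unramified, then $\eta^k=1$. So $\eta\pi$ and $\pi$ have the same local constants against all cuspidal representations of smaller degree. By the converse theorem [12], $\eta\pi\cong\pi$. If $n$ is a power of $p$, a single $\pi_i$ attains the divisor $k$. ∎

The constants $\varepsilon(\pi\times\pi_i,\psi)$ can be computed from the types, using the explicit Whittaker functions of [24]. If $\mathrm{Sw}(\pi)$ is prime to $n$, the trivial character of $F^\times$ serves as $\pi_i$, as in [5]. If $\pi$ is totally ramified and $\nu(\pi)>0$, this subsection is not needed, since 5.1 gives $\sigma$ exactly.

**6.4.** We return to the invariants of [5]. Let $\pi\in\mathscr A_{p^r}(F)$ be totally wild, with $r\ge1$. Thus $K=F$ and $T=T_r(F)$. Let $D$ be the group of characters of $T^\times$ which are trivial on the set
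$$\{\det\gamma:\ \gamma\in\mathfrak K_1,\ \Theta_{\pi'}(\gamma)\ne0\},$$
where $\mathfrak K_1$ is now formed in $\mathrm{GL}_{p^r}(T)$. By 2.2 Lemma (3), $D$ is the group of self-twists of $\sigma'$. It is therefore also the group of self-twists of $\sigma_T=\sigma|_{\mathscr W_T}$.

Define $E_\sigma$ by $\mathscr W_{E_\sigma}=\mathrm{Ker}\,\bar\sigma$, and let $\xi_\sigma$ be the character through which this group acts. These are the *p-kernel field* and *p-central character* of [5]. If $\sigma$ is primitive, its *imprimitivity field* $T_\sigma$ is the maximal tame sub-extension of $E_\sigma/F$.

**Theorem.** *The representation $\sigma$ is primitive if and only if both of the following hold:*

- (a) $|D|=p^{2r}$;
- (b) *if $S_E(\pi',\cdot)\ne0$, no field $K'$ with $T\subsetneq K'\subset E$ is Galois over $F$.*

*When $\sigma$ is primitive:*

1. *$T_\sigma$ is the fixed field of the kernel of the action of $\mathrm{Gal}(T/F)$ on $D$;*
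2. *$E_\sigma T/T$ is the abelian extension with character group $D$;*
3. *$\xi_\sigma$ agrees on $\mathscr P_{E_\sigma}$ with any character $\chi$ occurring in any $S_E(\pi',\cdot)$.*

*Proof.* Let $\sigma$ be primitive. By Koch [20] (see [5] 4.2), the self-twists of $\sigma|_{\mathscr W_{T_\sigma}}$ form the dual of $\mathrm{Gal}(E_\sigma/T_\sigma)\cong\mathbb F_p^{2r}$, and $\mathrm{Gal}(T_\sigma/F)$ acts faithfully on this group. Since $p^r\ge2r$, the exponent of $\mathrm{GL}_{2r}(\mathbb F_p)$ divides $p^re_r$. The argument of 6.1 Proposition then gives $T_\sigma\subset T$.

Restriction to $\mathscr W_T$ embeds these self-twists equivariantly in $D$. As $|D|\le p^{2r}$, it is a bijection. This proves (a), (1) and (2). Part (3) follows from 6.2 Theorem.

If a field $K'$ violated (b), then $\sigma_T$ would be induced from $\mathscr W_{K'}$. The restriction of $\sigma$ to this normal subgroup of $\mathscr W_F$ would not be isotypic, contrary to primitivity.

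Conversely, assume (a), and suppose $\sigma=\mathrm{Ind}_{F'/F}\tau$ with $F'\ne F$. Since $\sigma$ is totally wild, $\mathscr W_F=\mathscr W_{F'}\mathscr P_F$. So $\sigma_T$ is induced from $K'=F'T$, and $K'\ne T$.

By (a), the image of $\bar\sigma_T$ is abelian. The group $\mathscr W_{K'}$ contains the kernel of $\bar\sigma_T$, so it is normal in $\mathscr W_T$. It is also normalized by $\mathscr W_{F'}$, whence $K'/F$ is Galois.

The representation $\sigma'$ is likewise induced from a representation of $\mathscr W_{K'}$, whose projective image is a $p$-group. By the proof of 5.2 Theorem, $\sigma'$ is induced from some $E\in\mathscr E_{p^r}(T)$ containing $K'$. Thus (b) fails. ∎
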